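\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\title{On the Deligne--Simpson problem for arbitrary words\\ and the independence of their eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{tm}{Theorem}
\newtheorem{lm}[tm]{Lemma}
\newtheorem{cor}[tm]{Corollary}
\newtheorem{prop}[tm]{Proposition}
\newtheorem{rem}[tm]{Remark}
\newtheorem{rems}[tm]{Remarks}
\newtheorem{defi}[tm]{Definition}
\newcommand{\C}{{\bf C}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\tr}{\mathop{\rm tr}}
\newcommand{\eop}{\hfill$\Box$}
\begin{document}
\maketitle

\section{Introduction}
\subsection{Words in matrices}

Consider the free group $F$ on $r\geq 2$ generators and the variety
\[ X_n={\rm Hom}(F,SL(n,\C))=SL(n,\C)^r .\]
It is smooth and irreducible, and its only invertible regular functions are the
non-zero constants. For $w\in F$ and $\rho\in X_n$ let $\chi_w(\rho)$ be the
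characteristic polynomial of $\rho(w)$. It belongs to the space
$P_n\simeq\C^{n-1}$ of monic polynomials of degree $n$ with constant term
$(-1)^n$.

\begin{defi}
Two non-trivial words are {\em commensurable} if a non-zero power of one is
conjugate to a non-zero power of the other. A non-trivial word is
{\em indivisible} if it is cyclically reduced and is not a proper power. A
family of indivisible words is {\em admissible} if no member is conjugate to
another member or to the inverse of another member.
\end{defi}

Every family of pairwise incommensurable non-trivial words is obtained from an
admissible one by taking powers and conjugates.

We say that a property holds for a {\em general} point of an irreducible variety
if it holds on a non-empty Zariski open subset. ``For {\em almost all} $\nu$''
means ``for all but finitely many $\nu\in\C^*$''.

\subsection{The Deligne--Simpson problem for words}

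Fix non-trivial words $w_1,\ldots,w_s$ and ask the following question:

{\em For which conjugacy classes $C_1,\ldots,C_s\subset SL(n,\C)$ is there an
irreducible representation $\rho$ with $\rho(w_j)\in C_j$ for all $j$?}

When the words are the $r$ generators and the inverse of their product, this is
the Deligne--Simpson problem (DSP). In that case one prescribes the monodromy of
a local system on a punctured sphere along small loops around the punctures.
Here the loops are arbitrary. The first thing to decide is whether a general
tuple of classes can be realized, i.e. whether the map
\begin{equation}\label{chi}
\chi=(\chi_{w_1},\ldots,\chi_{w_s}):X_n\rightarrow (P_n)^s
\end{equation}
is dominant. Equivalently, one asks whether the $s(n-1)$ non-constant
coefficients of the characteristic polynomials are algebraically independent.

\begin{rems}\label{obstacles}
1) If two of the words are commensurable, then $\chi$ is not dominant for any
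$n\geq 2$.

2) The map $\chi$ is invariant under conjugation. For $n\geq 2$ dominance
therefore requires $s(n-1)\leq (r-1)(n^2-1)$. Thus no single $n$ can serve for
all $s$.
\end{rems}

\subsection{Earlier results}

For one word the answer is given by a theorem which we use throughout.

\begin{tm}\label{Borel}
{\rm (A.~Borel, \cite{Bo}.)} For $w\neq 1$ the map $X_n\rightarrow SL(n,\C)$,
$\rho\mapsto\rho(w)$, is dominant.
\end{tm}

The classical DSP was studied by C.~Simpson \cite{Si} and solved for generic
eigenvalues by V.~Kostov, see the account in \cite{Ko}. Its complete solution is
contained in \cite{CS}, \cite{CH} and \cite{Sh}.

The question of extending Borel's theorem to systems of words is raised in
\cite{BGGT} and in \cite[Remark 7.9]{BGK}, for the map with values in
$SL(n,\C)^s$; the map (\ref{chi}) is its version up to conjugacy. For $n=2$
dominance of $\chi$ fails already for two incommensurable words. Indeed,
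R.~Horowitz \cite{Ho} found arbitrarily large families of non-conjugate words
with the same trace on $X_2$. They account for the unbounded multiplicities in
the length spectra of hyperbolic surfaces, see \cite{Ra}.

Two given non-conjugate words are separated by traces in some dimension depending
on the words. S.~Lawton, L.~Louder and D.~McReynolds \cite{LLM} ask whether
non-conjugate words with equal traces exist in each fixed dimension $n\geq 3$.
For every $n$ there are linear relations between traces of non-conjugate words,
see \cite{DK}. We know of no published result which excludes algebraic relations
between the eigenvalues of two arbitrary incommensurable words in a dimension
independent of the words.

\subsection{The main results}

Set
\begin{equation}\label{n0}
m(s)=2\binom{24s-1}{11},\qquad n_0(s)=3s^2m(s)^3 .
\end{equation}
The number $n_0(s)$ is a polynomial in $s$. It depends neither on the words nor
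on $r$.

\begin{tm}\label{main}
Let $w_1,\ldots,w_s$ be non-trivial words and let $n\geq n_0(s)$. The map
(\ref{chi}) is dominant if and only if the words are pairwise incommensurable.
\end{tm}

\begin{cor}
For $n\geq n_0(s)$ and pairwise incommensurable words, the DSP for these words
has a solution for a general tuple of classes. The irreducible solutions, taken
up to conjugacy, form a smooth variety of pure dimension
$(r-1)(n^2-1)-s(n-1)$.
\end{cor}

Indeed, the irreducible representations form a dense open subset of $X_n$ on
which $PGL(n,\C)$ acts freely, and one applies generic smoothness to $\chi$.\eop

\medskip

For multiplicative relations one dimension suffices for all words at once.

\begin{tm}\label{mult}
Let $n\geq 24$ and let $w_1,\ldots,w_s$ be an admissible family, with $s$
arbitrary. On a ball in $X_n$ where each $\rho(w_j)$ has $n$ distinct eigenvalues
$\lambda_{j,1},\ldots,\lambda_{j,n}$, suppose that
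$\sum_{j,\alpha}\xi_{j,\alpha}\log\lambda_{j,\alpha}$ is constant, where
$\xi_{j,\alpha}\in\C$. Then $\xi_{j,\alpha}$ depends only on $j$.
\end{tm}

Hence, for $\rho$ outside a countable union of proper subvarieties of $X_n$, all
multiplicative relations between the eigenvalues of the words of any admissible
family are consequences of $\det\rho(w)=1$. The following geometric statement is
false for $d=2,3$ because of Horowitz's examples.

\begin{cor}\label{Schottky}
Let $d\geq 47$. Outside a set of measure zero of Schottky representations
$F\rightarrow SO^0(d,1)$, the lengths of the primitive unoriented closed
geodesics of the corresponding hyperbolic $d$-manifold are linearly independent
over ${\bf Q}$.
\end{cor}

\begin{rem}
Theorem~\ref{main} concerns general classes; we do not describe the exceptional
ones. We make no claim that the bounds $n_0(s)$, $24$ and $47$ are optimal. By
Remarks~\ref{obstacles}, the best possible $n_0(s)$ grows at least linearly.
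\end{rem}

\subsection{Plan of the proofs}

From now on $w_1,\ldots,w_s$ is an admissible family. This is no restriction in
Theorem~\ref{main}: necessity was noted in Remarks~\ref{obstacles}, and raising
the roots of a polynomial to a non-zero power defines a surjective map
$P_n\rightarrow P_n$.

We first prescribe one eigenvalue of one word. Set
\[ H(w)=\{(\rho,z)\in X_m\times\C^*\mid\det(z-\rho(w))=0\}, \]
and let $D_\nu(w)\subset X_m$ be the fibre of $H(w)$ over $z=\nu$.

\begin{prop}\label{irred}
Let $w$ be indivisible and let $m\geq 4$. Then $H(w)$ is irreducible, and for
almost all $\nu$ the hypersurface $D_\nu(w)$ is reduced and irreducible.
\end{prop}

For non-commutative polynomials an analogous statement, with the size of the
matrices depending on the polynomial, is due to J.~Vol\v{c}i\v{c} \cite{Vo}. For
$m=2$ the question is studied in \cite{BK}.

\begin{defi}
A representation $\rho$ is {\em regular} if each matrix $\rho(w_j)$ has distinct
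eigenvalues. Its {\em spectrum} is the disjoint union of the spectra of
$\rho(w_1),\ldots,\rho(w_s)$. A {\em weight} is a complex function $\xi$ on the
spectrum. It is a {\em relation} if the covector
$\sum_\lambda\xi(\lambda)\,d\log\lambda$ vanishes at $\rho$. The weights which
are constant on the spectrum of each word are relations; we call them
{\em trivial}.
\end{defi}

\begin{prop}\label{separ}
Let $m\geq 12$. For each $j$ and almost all $\nu$ the following holds. Given any
finite set $B\subset\C$, a general point of $D_\nu(w_j)$ is regular and no
element of its spectrum lies in $B$, except possibly the eigenvalue $\nu$ of
$w_j$.
\end{prop}

The next proposition excludes relations given by one formula for all $\rho$.

\begin{prop}\label{universal}
Let $g_1,\ldots,g_s$ be rational functions of one variable. If the rational
$1$-form
\[ \omega=\sum_j\tr\bigl(g_j(\rho(w_j))\,d\rho(w_j)\,\rho(w_j)^{-1}\bigr) \]
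vanishes on $X_{m(s)}$, then all $g_j$ are constant.
\end{prop}

We then consider block triangular representations with many general diagonal
blocks. By letting eigenvalues of different blocks collide, we show that their
relations are governed by rational functions as in Proposition~\ref{universal}.
This gives

\begin{prop}\label{norel}
For $n\geq n_0(s)$ there is a regular $\rho\in X_n$ all of whose relations are
trivial.
\end{prop}

The logarithms of $n-1$ of the eigenvalues of each $\rho(w_j)$ are local
coordinates on $(P_n)^s$ near $\chi(\rho)$. For $\rho$ as in the proposition their
differentials on $X_n$ are linearly independent. Hence $\chi$ is a submersion at
$\rho$, and Theorem~\ref{main} follows.

Moving eigenvalues by deforming a reducible tuple at which a differential is
surjective is the method used for the classical DSP in \cite[Section 2]{Ko}.
There surjectivity is equivalent to the triviality of the centralizer. For
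arbitrary words we obtain it by means of the sequences introduced in
Section~\ref{tool}. The four propositions are proved in Section~\ref{PM}, and
Theorem~\ref{mult} and Corollary~\ref{Schottky} in Section~\ref{PMult}.

\section{The main tool: sequences along a word}\label{tool}

We write $x$ for a generator of $F$ and $y$ for a letter, i.e. a generator or its
inverse. Let $w=y_1\ldots y_L$ be indivisible. Extend the sequence $y_i$
periodically to $i\in\Z$ and define $p_i\in F$ by $p_0=1$, $p_i=p_{i-1}y_i$. Thus
$p_{i+L}=wp_i$. Set
\[ I_y=\{i\in\Z\mid y_{i+1}=y\ \ {\rm or}\ \ y_i=y^{-1}\}. \]
The two cases exclude each other. Put $\tau_y(i)=i+1$ in the first and
$\tau_y(i)=i-1$ in the second. Then $p_{\tau_y(i)}=p_iy$, and $\tau_y$ is a
bijection from $I_y$ onto $I_{y^{-1}}$.

Let $J_x$ be the set of those $i\in I_x$ for which $i$ and $\tau_x(i)$ both lie in
$[0,L]$. It is a system of representatives of $I_x$ modulo $L$. In sums over
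$J_x$ we write $\varepsilon_i=\tau_x(i)-i$. If every $\rho(x)$ is replaced by
$(1+c_x)\rho(x)$, then to first order in $c=(c_x)$ one has Fox's formula
\begin{equation}\label{Fox}
\delta\rho(w)\,\rho(w)^{-1}=\sum_x\sum_{i\in J_x}\varepsilon_i\,
\rho(p_i)c_x\rho(p_i)^{-1}.
\end{equation}
If $\rho=R\oplus R'$ and all $c_x$ lie in the upper right block, then (\ref{Fox})
is exact. We denote the resulting block triangular representation by
$[R,c,R']$.

Let $E_\nu=E_\nu(w)$ be the $L$-dimensional space of sequences $(a_i)_{i\in\Z}$
with $a_{i+L}=\nu a_i$. For $a\in E_\nu$ and $b\in E_{1/\nu}$ set
\[ \langle a,b\rangle_x=\sum_{i\in J_x}\varepsilon_ia_ib_i . \]
A sequence $a$ is orthogonal to all of $E_{1/\nu}$ for this pairing exactly when
it vanishes on $I_x$.

\begin{defi}
Let $\nu$ be a simple eigenvalue of $R(w)$, with left eigenvector $\eta$ and
right eigenvector $v$. The {\em left sequences} of $R$ are the elements
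$(\eta R(p_i)e)_i$ of $E_\nu$, where $e$ is any column vector. Its
{\em right sequences} are the elements $(e'R(p_i)^{-1}v)_i$ of $E_{1/\nu}$, where
$e'$ is any row vector. If $\nu$ is also a simple eigenvalue of $R'(w)$, with
right eigenvector $v'$, then the {\em coupling} of $R$ with $R'$ is the linear
form
\[ \kappa(R,R')(c)=\sum_x\sum_{i\in J_x}\varepsilon_i\,
\eta R(p_i)c_xR'(p_i)^{-1}v' . \]
\end{defi}

The values of $\kappa(R,R')$ on tuples $c$ with a single non-zero entry, of rank
one, are the pairings of the left sequences of $R$ with the right sequences of
$R'$. By (\ref{Fox}), the upper right block $C$ of $[R,c,R'](w)$ satisfies
\begin{equation}\label{block}
\eta Cv'=\nu\,\kappa(R,R')(c).
\end{equation}

Let $\tilde w$ be a second indivisible word, possibly equal to $w$; its data are
marked by a tilde. Call a subspace
$\Gamma\subset E_\nu(w)\times E_{\tilde\nu}(\tilde w)$ {\em stable} if for every
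$(a,\tilde a)\in\Gamma$ and every letter $y$ there is $(b,\tilde b)\in\Gamma$ with
$b=a\circ\tau_y$ on $I_y$ and $\tilde b=\tilde a\circ\tilde\tau_y$ on
$\tilde I_y$. For a left sequence such a translate is obtained by replacing $e$
by $R(y)e$.

The following lemma is a variant of the description of maps between band modules,
cf. \cite{Kr}.

\begin{lm}\label{graph}
Let $\Gamma$ be stable and let it project onto $E_\nu(w)$. Suppose that for every
$(a,\tilde a)\in\Gamma$ and every generator $x$, if $a=0$ on $I_x$, then
$\tilde a=0$ on $\tilde I_x$. Then $\Gamma$ is the graph of a linear map $\pi$. If
$\pi\neq 0$, then $\tilde w$ is conjugate to $w$ or to $w^{-1}$. If
$(\tilde w,\tilde\nu)=(w,\nu)$, then $\pi$ is a scalar.
\end{lm}

{\em Proof:} By stability the hypothesis holds for all letters. The sets
$\tilde I_y$ cover $\Z$, so $\Gamma$ is a graph.

Let $\delta_k\in E_\nu(w)$ be supported on $k+L\Z$, with value $1$ at $k$. Set
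$\pi_{i,k}=(\pi\delta_k)_i$, and let $i\in\tilde I_y$. If $k\notin I_y$, then
$\pi_{i,k}=0$ by hypothesis. If $k\in I_y$, then
$\delta_k=\delta_{\tau_y(k)}\circ\tau_y$ on $I_y$. Stability and the hypothesis
then give $\pi_{i,k}=\pi_{\tilde\tau_y(i),\tau_y(k)}$.

Hence, if $\pi_{i,k}\neq 0$, the infinite reduced word
$\tilde y_{i+1}\tilde y_{i+2}\ldots$ equals either $y_{k+1}y_{k+2}\ldots$ or
$y_k^{-1}y_{k-1}^{-1}\ldots$. Comparing minimal periods shows that $\tilde w$ is
conjugate to $w^{\pm 1}$.

For $\tilde w=w$ the second case cannot occur, because a non-trivial element of
$F$ is not conjugate to its inverse. The first case forces $i\equiv k$ modulo
$L$. So $\pi$ is diagonal, and $\pi_{i,i}=\pi_{i+1,i+1}$ for all $i$.\eop

\medskip

We also need one explicit curve in $X_2$. Choose $2r$ distinct real lines
$\ell_y$ in the plane. For each generator $x$ take a real nilpotent matrix $N_x$
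with image $\ell_x$, and $G_x\in SL(2,{\bf R})$ with $G_x\ell_{x^{-1}}=\ell_x$.
Define $V_t\in X_2$ by
\[ V_t(x)=(1+tN_x)G_x . \]
For each letter, $V_t(y)=tM_y+{\rm const}$, where $M_y$ has image $\ell_y$ and
kernel $\ell_{y^{-1}}$. The product of the matrices $M_y$ along a non-trivial
cyclically reduced word is therefore of rank one and not nilpotent. So {\em the
trace of $V_t$ on such a word is a polynomial in $t$ whose degree is the length
of the word.}

For large $t$ the larger eigenvalue of $V_t(w)$ can be written as $\gamma\mu^L$.
Here $\gamma\in{\bf R}^*$, and $\mu=t+O(1)$ is a convergent Laurent series with
real coefficients. We take $\mu$ as the parameter near infinity and write $V^\mu$
for $V_t$. The corresponding eigenvectors $\eta(\mu)$, $v(\mu)$ can be chosen
holomorphic and non-zero at $\mu=\infty$, with real Taylor coefficients. For large
$\nu=\gamma\mu^L$, the matrix $V_t(w)$ has the eigenvalue $\nu$ exactly at the $L$
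points $V^{\zeta\mu}$, $\zeta^L=1$.

\begin{lm}\label{span}
For large $\nu=\gamma\mu^L$ the left sequences of the representations
$V^{\zeta\mu}$, $\zeta^L=1$, span $E_\nu$, and their right sequences span
$E_{1/\nu}$.
\end{lm}

{\em Proof:} One has $\eta(\infty)M_{y_1}\cdots M_{y_L}=\gamma\eta(\infty)\neq 0$.
So for a general vector $e$ and $0\leq i<L$,
\[ \mu^{-i}\,\eta(\zeta\mu)V^{\zeta\mu}(p_i)e\longrightarrow\alpha_i\zeta^i
\quad(\mu\rightarrow\infty),\qquad
\alpha_i=\eta(\infty)M_{y_1}\cdots M_{y_i}e\neq 0 . \]
The matrix $(\alpha_i\zeta^i)_{\zeta,i}$ is invertible. For right sequences one
argues in the same way, using
$V^\mu(p_i)^{-1}v=\nu^{-1}V^\mu(y_{i+1}\ldots y_L)v$.\eop

\section{Proof of Theorem \ref{main}}\label{PM}

\subsection{Proof of Proposition \ref{irred}}

$1^0$. Suppose that $\det(z-\rho(w))$ has a proper monic factor over the function
field of $X_m$. The coefficients of this factor and of its cofactor are regular,
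because $X_m$ is normal. Their constant terms are then invertible, hence constant.
So a product of fewer than $m$ eigenvalues is constant, which contradicts
Theorem~\ref{Borel}. Thus $H=H(w)$ is reduced and irreducible.

Let $Y\rightarrow\C^*$ be the normalization of $\C^*$ in the algebraic closure of
$\C(z)$ in $\C(H)$. It is an irreducible curve, finite over $\C^*$. On the smooth
locus of $H$ the function $z$ factors through a morphism $\theta$ to $Y$. By
Bertini's theorem it suffices to prove that $Y\rightarrow\C^*$ has degree one.

$2^0$. The points $(\rho,\nu)$ at which $\nu$ is a simple eigenvalue are smooth
points of $H$. For large $\mu$ and $\nu=\gamma\mu^L$ put
$\theta(\mu)=\theta(V^\mu\oplus 1,\nu)$, where $1$ stands for a trivial
representation of the appropriate size.

Let $\rho$ be block triangular, with diagonal blocks of determinant one among
which is $V^\mu$, and let $\nu$ be a simple eigenvalue of $\rho(w)$. Then
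$\theta(\rho,\nu)=\theta(\mu)$. Indeed, one can join $\rho$ to $V^\mu\oplus 1$ by a
path along which $\nu$ stays a simple eigenvalue, and $\theta$ takes only finitely
many values along it.

The curve of all pairs $(V_t\oplus 1,z)\in H$ with $z\neq\pm 1$ maps onto a
cofinite subset of $Y$. So for large $\nu$ the fibre of $Y$ over $\nu$ consists of
the points $\theta(\zeta\mu)$, $\zeta^L=1$. We show that they coincide.

$3^0$. Let $\Sigma$ be the set of $L$-th roots of unity $\zeta$ for which
$\kappa(V^\mu,V^{\zeta\mu})$ does not vanish identically in $\mu$. All our series
have real coefficients, so complex conjugation gives $\Sigma=\Sigma^{-1}$.

We claim that the group $G$ generated by $\Sigma$ contains all $L$-th roots of
unity. Suppose not, and fix a large $\mu$. Let $U$ and $U_*$ be the spans of the
left and of the right sequences of the $V^{\zeta\mu}$ with $\zeta\in G$. Define
$U'$ and $U'_*$ in the same way with $\zeta\notin G$. For every generator $x$ one
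has
\[ \langle U,U'_*\rangle_x=\langle U',U_*\rangle_x=0 , \]
and Lemma~\ref{span} gives $U+U'=E_\nu$, $U_*+U'_*=E_{1/\nu}$.

Let $a\in U$, $a'\in U'$ and $a+a'=0$ on $I_x$. Then $a$ is orthogonal to both
$U_*$ and $U'_*$, so $a=0$ on $I_x$. Thus Lemma~\ref{graph} applies to the stable
space $\Gamma=\{(a+a',a)\mid a\in U,\ a'\in U'\}$. The resulting scalar $\pi$ is
the identity on $U\neq 0$ and vanishes on $U'\neq 0$, a contradiction.

$4^0$. Let $\zeta\in\Sigma$. For all large $\mu$ both $\kappa(V^\mu,V^{\zeta\mu})$
and $\kappa(V^{\zeta\mu},V^\mu)$ are non-zero. Choose $c$ on which the first form
does not vanish, and set $\rho=[V^\mu,c,V^{\zeta\mu}]\oplus 1$.

By (\ref{block}) the matrix $\nu-\rho(w)$ has corank one. Its right kernel is
spanned by $(v(\mu),0,0)$ and its left kernel by $(0,\eta(\zeta\mu),0)$. By
(\ref{Fox}), the derivative of $\det(\nu-\rho(w))$ in a direction $c'$ lying in
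the block $(2,1)$ is a non-zero multiple of $\kappa(V^{\zeta\mu},V^\mu)(c')$. Hence
$(\rho,\nu)$ is a smooth point of $H$.

For $\mu'\neq\mu$ close to $\mu$ set $\rho'=[V^{\mu'},c,V^{\zeta\mu}]\oplus 1$. By
$2^0$, the map $\theta$ takes the value $\theta(\mu')$ at
$(\rho',\gamma\mu'^L)$ and the value $\theta(\zeta\mu)$ at $(\rho',\nu)$. Both
points tend to $(\rho,\nu)$ as $\mu'\rightarrow\mu$. So
$\theta(\mu)=\theta(\zeta\mu)$. Together with $2^0$ and $3^0$ this proves the
proposition.\eop

\begin{cor}\label{spancor}
Let $m\geq 4$. For almost all $\nu$, the eigenvalue $\nu$ is simple on a dense
open subset of $D_\nu(w)$. The left sequences of the points of any Zariski dense
part of this subset span $E_\nu$, and their right sequences span $E_{1/\nu}$. In
particular, $\kappa(R,R')\neq 0$ for general points $R$, $R'$ of the hypersurfaces
$D_\nu(w)$ in any two sizes $\geq 4$.
\end{cor}

Indeed, the set of $\nu$ for which the sequences of the points
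$V_t\oplus 1\in D_\nu(w)$ span is constructible, and it contains all large $\nu$ by
Lemma~\ref{span}. So it is cofinite. Since $D_\nu(w)$ is irreducible, a linear form
which kills the sequences of a dense set of points kills those of the points
$V_t\oplus 1$.\eop

\subsection{Proof of Proposition \ref{separ}}

$1^0$. A proper closed subset of $X_m$ contains $D_\nu(w_j)$ for only finitely
many $\nu$. By Theorem~\ref{Borel} the regular representations form a dense open
set, so this set meets almost all $D_\nu(w_j)$. By the same theorem, for almost
all $\nu$ the polynomials $\chi_{w_j}(\rho)$, $\rho\in D_\nu(w_j)$, are dense among
those with the root $\nu$. So their other roots avoid $B$ for general $\rho$.

It remains to treat two different words $w$, $\tilde w$ of the family. Suppose
that for infinitely many $\nu$ there is $\tilde\nu$ with
$D_\nu(w)\subset D_{\tilde\nu}(\tilde w)$. Each $\tilde\nu$ occurs for only
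finitely many $\nu$. So we can choose $\nu,\tilde\nu\neq 1$ for which
Proposition~\ref{irred} and Corollary~\ref{spancor} hold in sizes $4$ and $m$. The
two reduced irreducible hypersurfaces then coincide, whence
\begin{equation}\label{prop}
\det(\nu-\rho(w))={\rm const}\cdot\det(\tilde\nu-\rho(\tilde w)),\qquad
{\rm const}\neq 0 .
\end{equation}
Adding trivial summands, one gets the same identity, with other non-zero
constants, on $X_{12}$ and on $X_4$. Denote by $D\subset X_4$ the common
hypersurface.

$2^0$. Take a general triple $(R_1,R_2,R_3)\in D^3$ and let $R_k$ vary in a small
neighbourhood $\Omega_k\subset D$ of its initial value. Choose eigenvectors
$\eta_k$, $v_k$ of $R_k(w)$ for $\nu$, holomorphic on $\Omega_k$, with
$\eta_kv_k=1$. Do the same for $\tilde w$. The couplings
$\kappa_{kl}=\kappa(R_k,R_l)$ and $\tilde\kappa_{kl}$, $k\neq l$, are non-zero.

Put
\[ \rho(x)=\exp(c_x)\,(R_1\oplus R_2\oplus R_3)(x), \]
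where $c$ has only the three blocks $c^{12}$, $c^{23}$, $c^{31}$. At $c=0$ the
eigenvalue $\nu$ is semisimple of multiplicity three. So the expansion of
$\det(\nu-\rho(w))$ in $c$ begins with a multiple of the $3\times 3$ determinant
$\det(\eta_k\,\delta\rho(w)\,v_l)$. By (\ref{Fox}) this term is
\[ \beta(R_1)\beta(R_2)\beta(R_3)\,
\kappa_{12}(c^{12})\,\kappa_{23}(c^{23})\,\kappa_{31}(c^{31}). \]
Here $\beta(R)=-\nu\prod(\nu-\lambda)\neq 0$, the product being over the other
three eigenvalues of $R(w)$.

$3^0$. Compare the cubic terms in (\ref{prop}). The three linear forms depend on
disjoint sets of variables. Hence $\kappa_{kl}=f_{kl}(R_k,R_l)\tilde\kappa_{kl}$
for $kl=12,23,31$, with nowhere vanishing scalar functions $f_{kl}$. Moreover,
$f_{12}f_{23}f_{31}$ is a product of functions of $R_1$, $R_2$, $R_3$ separately.
Fixing $R_3$, we see that $f_{12}$ is the product of a function of $R_1$ and a
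function of $R_2$. After rescaling $\tilde\eta_1$ and $\tilde v_2$ we may
therefore assume that
\begin{equation}\label{equal}
\kappa_{12}=\tilde\kappa_{12}\quad{\rm on}\ \Omega_1\times\Omega_2 .
\end{equation}

$4^0$. Let $\Gamma$ be spanned by the pairs of left sequences for $w$ and
$\tilde w$ formed with the same $R_1\in\Omega_1$ and the same vector $e$. It is
stable, and by Corollary~\ref{spancor} it projects onto both $E_\nu(w)$ and
$E_{\tilde\nu}(\tilde w)$.

Let $b$, $\tilde b$ be right sequences formed with the same $R_2\in\Omega_2$ and
the same $e'$. By (\ref{equal}),
$\langle a,b\rangle_x=\langle\tilde a,\tilde b\rangle_x$ for all
$(a,\tilde a)\in\Gamma$. The sequences $\tilde b$ span
$E_{1/\tilde\nu}(\tilde w)$. So $a=0$ on $I_x$ implies $\tilde a=0$ on
$\tilde I_x$. By Lemma~\ref{graph} the word $\tilde w$ is conjugate to
$w^{\pm 1}$, contrary to admissibility.\eop

\subsection{Proof of Proposition \ref{universal}}

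$1^0$. The form $\omega$ is regular wherever no eigenvalue of any $\rho(w_j)$ is a
pole of $g_j$, and it is additive with respect to direct sums. Adding copies of a
fixed general representation of size $2$, we see that $\omega$ vanishes in every
even size $\leq m(s)$.

$2^0$. Suppose that one of the functions, say $g_1$, has a pole $z_0\in\C^*$. Fix a
general $V\in X_2$ and let $b_j^{\pm 1}$ be the eigenvalues of $V(w_j)$.
Restricting $\omega$ to the representations $A\otimes V$, $A\in X_{12}$, gives
\[ \sum_j\ \sum_{\lambda\in{\rm spec}\,A(w_j)}h_j(\lambda)\,d\log\lambda=0,\qquad
h_j(z)=g_j(b_jz)+g_j(z/b_j). \]
As $b_1$ is general, $h_1$ has a pole at $\nu=z_0/b_1$, and
Propositions~\ref{irred} and~\ref{separ} apply to $\nu$. At a general point of
$D_\nu(w_1)$ the eigenvalue $\lambda$ equal to $\nu$ has non-zero differential,
because the hypersurface is reduced. So its term has a pole there. All other terms
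are regular there by Proposition~\ref{separ}. This is impossible. Hence all $g_j$
are Laurent polynomials, $g_j=\sum_k\gamma_{j,k}z^k$.

$3^0$. The terms with $k=0$ contribute nothing to $\omega$, since the determinants
are constant. Thus
\[ \sum_j\sum_{k\neq 0}\frac{\gamma_{j,k}}{k}\,\tr\rho(w_j^k) \]
is constant in every even size $\leq m(s)$. Substitute
$\rho=V_t\otimes{\rm Sym}^lA$, where $A\in X_{12}$ and $0\leq l\leq 24s-12$. Its
size is $2\binom{l+11}{11}\leq m(s)$.

The polynomial $\tr V_t(w_j^k)$ has degree $|k|L_j$, where $L_j$ is the length of
$w_j$. Suppose that some $g_j$ is not constant, and take the coefficient of the
highest power of $t$ which occurs. We get
\begin{equation}\label{top}
\sum_{u\in T}\beta_u\tr{\rm Sym}^lA(u)=0\qquad(0\leq l\leq 24s-12).
\end{equation}
Here the constants $\beta_u\neq 0$ depend neither on $A$ nor on $l$. The set $T$
is non-empty and contains, for each $j$, at most two powers of $w_j$, inverse to
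each other.

$4^0$. The left-hand sides of (\ref{top}) are the first Taylor coefficients of
\[ \sum_{u\in T}\frac{\beta_u}{\det(1-zA(u))} . \]
Over the product of the denominators, this function has a numerator of degree at
most $12(2s-1)$. So it vanishes identically, for every $A$.

Now let $w_j^k\in T$, take a general $\nu$, and let $A$ be a general point of
$D_\nu(w_j)$. By Proposition~\ref{separ}, and since $\nu^k\neq\nu^{-k}$, the number
$\nu^k$ is an eigenvalue of $A(u)$ for no other $u\in T$. So the function has a pole
at $z=\nu^{-k}$, a contradiction.\eop

\subsection{Collision of two eigenvalues}

Let $\rho$ be regular and let $\xi$ be a weight. Denote by $Z_j$ the matrix which
acts by $\xi(\lambda)$ on the $\lambda$-eigenline of $\rho(w_j)$, for every
$\lambda$. Set
\[ S_x(\rho,\xi)=\sum_j\ \sum_{i\in J_x(w_j)}\varepsilon_i\,
\rho(p_i)^{-1}Z_j\,\rho(p_i), \]
where $p_i$ and $\varepsilon_i$ refer to the word $w_j$. By (\ref{Fox}), the
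covector $\sum\xi(\lambda)\,d\log\lambda$ takes the value
$\sum_x\tr(S_xc_x)$ on a tuple $c$ of traceless matrices. So {\em $\xi$ is a
relation if and only if all matrices $S_x(\rho,\xi)$ are scalar.}

Let $R$, $R'$ be regular, of sizes $\geq 12$, with weights $\xi$, $\xi'$. Suppose
that $R(w_j)$ and $R'(w_j)$ have no common eigenvalue for any $j$. Then $[R,c,R']$
is regular and $(\xi,\xi')$ is a weight for it. Denote by
\[ Q(R,c,R';\xi,\xi') \]
the tuple of the upper right blocks of the corresponding matrices $S_x$. It is
linear in $c$ and linear in $(\xi,\xi')$.

\begin{defi}
A triple $(R,c,R')$ with $R$, $R'$ regular is a {\em simple collision} at
$(w_j,\nu)$ if $\nu$ is a common eigenvalue of $R(w_j)$ and $R'(w_j)$, there is no
other common eigenvalue for any word of the family, and
$\kappa(R,R')(c)\neq 0$, $\kappa(R',R)\neq 0$.
\end{defi}

By Proposition~\ref{separ} and Corollary~\ref{spancor}, for almost all $\nu$ a
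general triple with $R$ and $R'$ in the hypersurfaces $D_\nu(w_j)$ is a simple
collision.

\begin{lm}\label{collision}
Suppose that a sequence of solutions of $Q=0$ converges to $(R,c,R';\xi,\xi')$,
where $(R,c,R')$ is a simple collision at $(w_j,\nu)$. Then $\xi$ and $\xi'$ take
the same value at the eigenvalue $\nu$ of $w_j$.
\end{lm}

{\em Proof:} Consider a term of the sequence. For each word, the diagonal blocks of
the matrix $Z$ stay bounded. Let $C$ be the upper right block of the value of the
word. Since $Z$ commutes with this value, the upper right block of $Z$ is
\[ \sum_{\lambda,\lambda'}\frac{\xi'(\lambda')-\xi(\lambda)}{\lambda'-\lambda}\,
\Pi_\lambda C\,\Pi'_{\lambda'} , \]
where $\Pi_\lambda=v\eta$ and $\Pi'_{\lambda'}=v'\eta'$ are the spectral projectors
of the diagonal blocks. So all terms of $Q$ stay bounded, except possibly the one
with $\lambda,\lambda'\rightarrow\nu$ for the word $w_j$. Its $x$-component is
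\[ \frac{\xi'(\lambda')-\xi(\lambda)}{\lambda'-\lambda}\ (\eta Cv')
\sum_{i\in J_x}\varepsilon_i\,R(p_i)^{-1}v\,\eta'R'(p_i). \]
By (\ref{block}), $\eta Cv'$ has a non-zero limit. The last sums tend to the
matrices representing the linear form $\kappa(R',R)\neq 0$. As $Q=0$, the fraction
must stay bounded.\eop

\begin{cor}\label{detect}
Fix two sizes $\geq 12$. For general $R$ and for every weight $\xi\neq 0$ of $R$,
the expression $Q(R,c,R';\xi,0)$ does not vanish identically in $(c,R')$. The same
holds with the roles of $R$ and $R'$ exchanged.
\end{cor}

Indeed, the points $(R,\nu)$ which take part in a simple collision form a dense
constructible subset of the irreducible variety $H(w_j)$. So for general $R$ every
element of the spectrum takes part in one. Apply the lemma to an element at which
$\xi\neq 0$.\eop

\subsection{Proof of Proposition \ref{norel}}

$1^0$. Put $m=m(s)$, $N=\lfloor n/m\rfloor$ and $m_1=n-(N-1)m$. Then
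$m\leq m_1<2m$ and $N\geq 3s^2m^2$.

For $K\geq 1$ take regular representations $R_1\in X_{m_1}$ and
$R_2,\ldots,R_K\in X_m$ whose direct sum is regular, and tuples $c^{kl}$ of matrices
for $1\leq k<l\leq K$. Consider the following linear system for weights $\xi^k$ of
the $R_k$:
\[ ({\cal S}_K)\qquad
\xi^k\ \mbox{is a relation for}\ R_k,\qquad
Q(R_k,c^{kl},R_l;\xi^k,\xi^l)=0\quad(k<l). \]
Let $d_K$ be the dimension of its solution space for general data. The trivial
weights of the direct sum are solutions, so $d_K\geq s$. We prove that $d_N=s$.

$2^0$. Let $K\geq sm$. We claim that for general data the restriction map from
solutions of $({\cal S}_{K+1})$ to solutions of $({\cal S}_K)$ is injective. An
element of its kernel is a weight $\xi$ of $R_{K+1}$ with
\[ Q(R_k,c^{k,K+1},R_{K+1};0,\xi)=0\qquad(k\leq K). \]
The weights of $R_{K+1}$ form a space of dimension $sm$. Fix a general $R_{K+1}$
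and choose the pairs $(R_k,c^{k,K+1})$ one after another. By
Corollary~\ref{detect}, each general choice lowers the dimension of the space of
such $\xi$, as long as it is non-zero. This proves the claim.

Thus $d_K$ does not increase for $K\geq sm$. Also $d_{sm}\leq sm(sm+1)$. Hence
there is $K$ with
\[ sm\leq K\leq sm+2sm(sm+1)\leq N,\qquad d_K=d_{K+1}=d_{K+2}. \]
It suffices to show that $d_K=s$.

$3^0$. Fix general data for $({\cal S}_K)$ and a solution
$(\xi^1,\ldots,\xi^K)$. Let $q=(R,c^1,\ldots,c^K)$ denote the data needed to add one
more block $R\in X_m$. For general $q$ our solution has a unique extension $\xi_q$
to this block. The matrices $Z_j$ of $\xi_q$ are the unique solution of a linear
system depending rationally on $q$, so they are rational in $q$. Hence the value of
$\xi_q$ at an eigenvalue $\nu$ of $R(w_j)$ is a rational function $f_j(q,\nu)$ on
the product of $H(w_j)$ with the space of tuples $(c^1,\ldots,c^K)$.

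Since $d_{K+2}=d_K$, the solution also extends to two further general blocks, with
data $q$ and $q'$, joined by a general tuple $c$. By uniqueness the two new weights
are $\xi_q$ and $\xi_{q'}$. Therefore
\[ Q(R,c,R';\xi_q,\xi_{q'})=0 \]
for general $(q,c,q')$.

For almost all $\nu$, general data $q$, $q'$ with $R,R'\in D_\nu(w_j)$ lie in the
domain of definition of $\xi_q$. With a general $c$ they give a simple collision.
Lemma~\ref{collision} shows that $f_j(q,\nu)=f_j(q',\nu)$. So $f_j$ is constant on
the general fibres of the function $\nu$, i.e. $f_j(q,\nu)=g_j(\nu)$ for a rational
function $g_j$.

$4^0$. The weight $\xi_q$ is a relation for $R$. This says that the form $\omega$
built from $g_1,\ldots,g_s$ vanishes on $X_m$. By Proposition~\ref{universal} the
$g_j$ are constant. After subtracting a trivial solution we may assume that
$\xi_q=0$. Then $Q(R_k,c^k,R;\xi^k,0)=0$ for general $(c^k,R)$, and
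Corollary~\ref{detect} gives $\xi^k=0$ for all $k\leq K$. Hence $d_K=s$, and so
$d_N=s$.

$5^0$. Take general data for $({\cal S}_N)$. Let $c_x$ be the strictly block upper
triangular matrix with blocks $c_x^{kl}$, and set
\[ \rho_t(x)=(1+tc_x)\,(R_1\oplus\ldots\oplus R_N)(x). \]
This is a regular point of $X_n$, and its spectrum does not depend on $t$. For a
weight $\xi=(\xi^1,\ldots,\xi^N)$ the matrices $S_x(\rho_t,\xi)$ are block upper
triangular. Their diagonal blocks are $S_x(R_k,\xi^k)$, and their blocks in position
$(k,l)$, $k<l$, form the tuple
\[ t\,Q(R_k,c^{kl},R_l;\xi^k,\xi^l)+O(t^2). \]

If $\xi$ is a relation for $\rho_t$, then the diagonal blocks are scalar and the
other blocks vanish. After the latter equations are divided by $t$, these linear
conditions tend to $({\cal S}_N)$ as $t\rightarrow 0$. By semicontinuity of rank, for
small $t\neq 0$ the relations of $\rho_t$ form a space of dimension at most $s$. So
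they are all trivial.\eop

\section{Proofs of Theorem \ref{mult} and Corollary \ref{Schottky}}\label{PMult}

\subsection{Proof of Theorem \ref{mult}}

The regular representations form a connected subset of $X_n$. Continue the identity
$\sum\xi_{j,\alpha}\,d\log\lambda_{j,\alpha}=0$ analytically to a regular point
$R\oplus R'$, where $R\in X_{12}$ and $R'\in X_{n-12}$. This distributes the numbers
$\xi_{j,\alpha}$ into two weights $\xi$, $\xi'$, and $Q(R,c,R';\xi,\xi')=0$ for all
nearby $R$, $R'$ and all $c$.

With these constant weights, $Q$ is meromorphic on the product of the space of
tuples $c$ and the universal covers of the regular loci of $X_{12}$ and $X_{n-12}$.
So it vanishes identically there.

Fix $j$, an eigenvalue $\lambda$ of $R(w_j)$ and an eigenvalue $\lambda'$ of
$R'(w_j)$. In both sizes $H(w_j)$ is irreducible, so over the regular locus it is a
connected covering. We can therefore continue $(R,\lambda)$ and $(R',\lambda')$
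independently to a simple collision of these two eigenvalues. By
Lemma~\ref{collision}, $\xi(\lambda)=\xi'(\lambda')$. As $\lambda$ and $\lambda'$
were arbitrary, $\xi_{j,\alpha}$ does not depend on $\alpha$.\eop

\subsection{Proof of Corollary \ref{Schottky}}

$1^0$. Finitely many distinct primitive unoriented closed geodesics correspond to
an admissible family $w_1,\ldots,w_s$. Their lengths are the numbers
$\log\lambda_j$, where $\lambda_j>1$ is the largest eigenvalue of $\rho(w_j)$. There
are countably many possible relations $\sum k_j\log\lambda_j=0$ with rational $k_j$.
So it suffices to show that a relation which holds on a set of positive measure has
all $k_j=0$.

$2^0$. By analyticity such a relation holds on an open set of real
representations. Hence it holds on an open subset of
${\rm Hom}(F,SO(d+1,\C))$.

Put $n=\lfloor(d+1)/2\rfloor\geq 24$. For $A\in X_n$ consider the orthogonal
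representation $A\oplus A^*$, with a trivial summand of size one added if $d+1$ is
odd. By Theorem~\ref{Borel} it is regular for general $A$. So the regular
representations form a non-empty Zariski open, hence connected, subset of
${\rm Hom}(F,SO(d+1,\C))$. We can continue the relation within this subset to a
point of the above form.

$3^0$. If $d+1$ is odd, the eigenvalue $1$ is present all along the path, and the
continuation of $\lambda_j$ stays different from it. So on $X_n$ each $\lambda_j$
becomes one eigenvalue of $A(w_j)$, or the inverse of one. We obtain an identity as
in Theorem~\ref{mult} in which, for each $j$, one coefficient is $\pm k_j$ and the
other $n-1$ are zero. Hence all $k_j=0$.\eop

\begin{thebibliography}{BGGT}
\bibitem[BGK]{BGK} T.~Bandman, S.~Garion, B.~Kunyavskii, Equations in simple matrix
groups: algebra, geometry, arithmetic, dynamics, arXiv:1302.4667.
\bibitem[BK]{BK} T.~Bandman, B.~Kunyavskii, Criteria for equidistribution of
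solutions of word equations on $SL(2)$, J. Algebra 382 (2013), 282--302.
\bibitem[Bo]{Bo} A.~Borel, On free subgroups of semi-simple groups, Enseign. Math.
29 (1983), 151--164.
\bibitem[BGGT]{BGGT} E.~Breuillard, B.~Green, R.~Guralnick, T.~Tao, Strongly dense
free subgroups of semisimple algebraic groups, Israel J. Math. 192 (2012), 347--379.
\bibitem[CH]{CH} W.~Crawley-Boevey, A.~Hubery, The Deligne--Simpson problem,
arXiv:2509.11998.
\bibitem[CS]{CS} W.~Crawley-Boevey, P.~Shaw, Multiplicative preprojective algebras,
middle convolution and the Deligne--Simpson problem, Adv. Math. 201 (2006),
180--208.
\bibitem[DK]{DK} D.~Das, A.~Kabiraj, Non-injectivity of the trace map for character
varieties, arXiv:2605.18649.
\bibitem[Ho]{Ho} R.~Horowitz, Characters of free groups represented in the
two-dimensional special linear group, Comm. Pure Appl. Math. 25 (1972), 635--649.
\bibitem[Ko]{Ko} V.~P.~Kostov, On the weak Deligne--Simpson problem for index of
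rigidity 2, with an appendix by O.~Gabber, arXiv preprint, 2002.
\bibitem[Kr]{Kr} H.~Krause, Maps between tree and band modules, J. Algebra 137
(1991), 186--194.
\bibitem[LLM]{LLM} S.~Lawton, L.~Louder, D.~B.~McReynolds, Decision problems,
complexity, traces, and representations, Groups Geom. Dyn. 11 (2017), 165--188.
\bibitem[Ra]{Ra} B.~Randol, The length spectrum of a Riemann surface is always of
unbounded multiplicity, Proc. Amer. Math. Soc. 78 (1980), 455--456.
\bibitem[Sh]{Sh} C.~Shu, The tame Deligne--Simpson problem, arXiv:2509.11841.
\bibitem[Si]{Si} C.~Simpson, Products of matrices, Canadian Math. Soc. Conf. Proc.
12 (1992), 157--185.
\bibitem[Vo]{Vo} J.~Vol\v{c}i\v{c}, Free Bertini's theorem and applications,
arXiv:1908.08948.
\end{thebibliography}

\end{document}
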